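\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lie}{\mathfrak}
\newcommand{\Sp}{\mathrm{Sp}}
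\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Langlands duality for real character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex semisimple group. We consider the representations of a punctured surface group, with generic elliptic boundary holonomy, in all the real forms of $G$ which have a compact Cartan subgroup. We prove that the cohomology of these character varieties, taken together with their twisted sectors, is unchanged when $G$ is replaced by its Langlands dual. The proof obtains the real character varieties by reducing the $p$-adic Hitchin system over a ball of fractional radius. As an application we relate the Betti numbers for the real symplectic groups to those for the odd orthogonal groups.
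\end{abstract}

\maketitle

\section{Introduction}

Fix a closed Riemann surface $X$ whose genus $g$ is at least $2$. Since the work of Goldman \cite{Gol} and Hitchin \cite{Hit}, the topology of the character varieties of $\pi_1X$ in real Lie groups has mostly been studied one group at a time. The answers contain a coincidence. For $\Sp(4,\R)$ there are $3\cdot2^{2g+1}+4g-8$ connected components with maximal Toledo invariant and $4g-5$ others \cite{Got,GM}. For $\SO(2,3)$ there are only $2^{2g+1}+4g-5$ maximal components \cite{BGG}. There are also $2^{2g+2}-4$ with non-zero first Stiefel--Whitney class \cite{ABC} and, by the count which Gothen and Oliveira \cite{GO} completed using quadratic pairs, $4g-4$ more. Both totals equal
\[
3\cdot 2^{2g+1}+8g-13.
\]
The homomorphism $\Sp(4,\R)\to\SO(2,3)$ does not explain this, since it is neither injective nor surjective on components. However, the complexifications of the two groups are Langlands dual.

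In this paper we show that Langlands duality does govern the cohomology of real character varieties, in every degree and every Lie type. We puncture $X$ and impose generic elliptic holonomy around the punctures, so that only orbifold singularities occur.

The first part of the paper concerns Higgs bundles. Let $G$ be a connected complex semisimple group with Langlands dual $\check G$, and let $h\colon\cM\to\cB$ be the Hitchin map on the stack of stable parabolic $G$-Higgs bundles. The base $\cB$ is the same for $G$ and $\check G$. A root of unity $\zeta$ acts on $\cM$ by scaling the Higgs field. Its fixed points are Higgs bundles for real groups when $\zeta=-1$, and cyclic Higgs bundles in general \cite{GR}. Each component $Y$ of the fixed stack has an even integer index $\ind Y$, a normalization of its Chen--Ruan degree shift. We prove the following (Theorem~\ref{thm:higgs}).

\begin{theorem*}
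Let $\zeta$ be a root of unity, and choose any generic parabolic weights for $G$ and for $\check G$. Then the complex $\bigoplus_Y Rh_*\C_Y[-\ind Y]$ formed for $G$ is isomorphic to the one formed for $\check G$.
\end{theorem*}

The second part treats surface groups. Let $D\subset X$ be finite and non-empty, and prescribe a generic conjugacy class of finite order in $G$ at each point of $D$. Let $\tau$ be the conjugation of $G$ fixing a maximal compact subgroup $H$. For $s\in H$ put
\[
G_s=\{x\in G\mid s\,\tau(x)\,s^{-1}=x\}.
\]
This is a real form of the centralizer of $s^2$. When $s^2$ is central it is a real form of $G$, and every real form with a compact Cartan subgroup arises in this way. The remaining $s$ give the twisted sectors. Let $\cR_s$ be the space of representations $\pi_1(X\smallsetminus D)\to G_s$ with boundary holonomy in the prescribed classes, modulo conjugation by $G_s$. The index of a component of $\cR_s$ can be read off from the Goldman form; it is non-negative, and it vanishes if $s^2$ is central. Set
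\begin{equation}\label{eq:total}
\bH^k(G)=\bigoplus_{[s]}\ \bigoplus_{Y\in\pi_0(\cR_s)}H^{k-\ind Y}(Y,\C),
\end{equation}
where $[s]$ runs over the conjugacy classes of $H$. The sum is finite.

This space has two decompositions. If $Z$ is the centre of $G$, then $\Gamma=H^1(X,Z)$ acts by twisting representations, and we write $\bH^*(G)_\kappa$ for the part on which it acts by a character $\kappa$. On the other hand, each $Y$ has a characteristic class $w(Y)\in H^1(X,\pi_1G)$, which is the first Stiefel--Whitney class for orthogonal groups, and we write $\bH^*(G)^{\kappa}$ for the sum over the $Y$ with $w(Y)=\kappa$. The characters for $G$ are the characteristic classes for $\check G$. Our main result (Theorem~\ref{thm:real}) says that the two decompositions are exchanged.

\begin{theorem*}
For every $G$, all generic boundary classes for $G$ and for $\check G$, and every character $\kappa$ of $\Gamma$, there is an isomorphism of graded vector spaces
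\[
\bH^*(G)_\kappa\cong\bH^*(\check G)^{\kappa}.
\]
In particular $\bH^*(G)\cong\bH^*(\check G)$, and this space does not depend on the boundary classes.
\end{theorem*}

For example, the character varieties of $\Sp(2\ell,\R)$ and $\Sp(a,\ell-a)$ are collectively dual to those of the groups $\SO(a,2\ell+1-a)$, with explicit twisted sectors (Corollary~\ref{cor:BC}). In degree zero, the theorem trades components that are permuted by $\Gamma$, as the Teichm\"uller components of $\SL(2,\R)$ are, for components that are distinguished by a characteristic class. The last assertion is a conservation law. The individual spaces $\cR_s$ change when the boundary classes cross a wall, as the moduli spaces of \cite{GO} do, but these changes cancel in \eqref{eq:total}.

Let us compare this with earlier work. For the complex moduli spaces, that is for $\zeta=1$, such a symmetry was conjectured by Hausel and Thaddeus \cite{HT}. It was proved for $\SL_n$ by Groechenig, Wyss and Ziegler \cite{GWZ1} and by Maulik and Shen \cite{MS}; parabolic versions in type A are in \cite{GO2,Sh}. For general $G$, point counts over the anisotropic locus are compared in \cite{GWZ2}. A statement for $\zeta=1$ does not formally imply one for real groups, because $\zeta$ acts trivially on the cohomology of $\cM$. Our duality also differs from the duality of branes in \cite{BaS,Hit2}, which matches a real character variety with a sheaf on the dual complex moduli space.

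We use the $p$-adic integration method of \cite{GWZ1,GWZ2}. The comparison of volumes of dual fibres and the twisting by $\Gamma$ are taken from there, and they rest on the duality of Donagi--Pantev \cite{DP} and Chen--Zhu \cite{CZ}. Two observations are added. The first is that, over a ball of fractional radius in $\cB$, the volume of the Hitchin system counts the fixed points of a root of unity. This is a variant of the orbifold formula of \cite{DL,Yas}, and a global analogue of the way graded Lie algebras arise from Moy--Prasad filtrations \cite{RY}. The second is that a full flag at one point trivializes the torsors and gerbes which would otherwise enter the duality.

Section~\ref{sec:higgs} introduces the moduli stacks and their fixed loci, and Section~\ref{sec:generic} describes the generic Hitchin fibres. Section~\ref{sec:volumes} contains the two volume computations, which are combined in Section~\ref{sec:duality}. Section~\ref{sec:real} passes to representations, and ends by stating which cases are not covered.

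\section{Parabolic Higgs bundles}\label{sec:higgs}

\subsection{Parabolic Higgs bundles and their moduli}

Let $G$ be a connected complex semisimple group of rank $r$, with centre $Z$. Fix a maximal torus and a Borel subgroup $T\subset B$, let $W$ be the Weyl group, and put $\lie c=\lie t/W$. Let $D=\{x_1,\dots,x_n\}\subset X$ with $n\geq1$, and let $L=K(D)$, where $K$ is the canonical bundle. The residue trivializes $L$ at each $x_i$. A check accent denotes the corresponding object for $\check G$.

A \emph{parabolic bundle} is a principal $G$-bundle $E$ on $X$ with a reduction to $B$ at each $x_i$. Its \emph{type} is its class in $\pi_1G$. Let $\lie b(E)\subset\ad E$ be the sheaf of sections whose value at each $x_i$ lies in the given Borel subalgebra. Define $\lie n(E)\subset\lie b(E)$ in the same way, using the nilradical.

\begin{definition}
A \emph{parabolic Higgs bundle} is a pair $(E,\varphi)$, where $E$ is a parabolic bundle and $\varphi\in H^0(X,\lie b(E)\otimes L)$. The images of the residues of $\varphi$ in $\lie b/\lie n=\lie t$ form an element $\res\varphi\in\lie t^n$. The pair is \emph{strongly parabolic} if $\res\varphi=0$.
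\end{definition}

\begin{definition}\label{def:generic}
A \emph{system of weights} consists of rational cocharacters $\alpha_1,\dots,\alpha_n$ of $T$ on which every positive root takes values in $(0,1)$. Put $t_i=\exp(2\pi\sqrt{-1}\alpha_i)$. The weights, or the classes of the $t_i$, are \emph{generic} if:
\begin{enumerate}
\item the centralizer of each $t_i$ in $G$ is $T$;
\item $\prod_i w_i(t_i)\notin[M,M]$ for all $w_i\in W$ and every proper Levi subgroup $M\supset T$.
\end{enumerate}
\end{definition}

These conditions exclude finitely many proper subvarieties of $T^n$. We fix generic weights for $G$ and, independently, for $\check G$.

Choose a Galois cover $\widetilde X\to X$ branched exactly over $D$, whose ramification index is a common denominator of the $\alpha_i$. Parabolic Higgs bundles are equivalent to equivariant $G$-bundles on $\widetilde X$ with isotropy $t_i$ over $x_i$, equipped with an invariant Higgs field with logarithmic poles over $D$. The strongly parabolic ones correspond to Higgs fields without poles; see \cite{BS} and \cite[\S2.4]{BKV}. This also holds when $G$ is not simply connected, since by condition (1) the automorphism group of the local model is exactly the Iwahori subgroup.

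\begin{definition}
The pair $(E,\varphi)$ is \emph{semistable} if, for every reduction of $E$ to a maximal parabolic subgroup $P$ compatible with $\varphi$, the adjoint bundle of the corresponding $P$-bundle on $\widetilde X$ has degree $\leq0$. It is \emph{stable} if all these degrees are negative.
\end{definition}

\begin{lemma}
Every semistable parabolic Higgs bundle is stable.
\end{lemma}

\begin{proof}
Suppose that the degree vanishes for a reduction to $P$, with Levi factor $M$. The character group of $M$ has rank one, so every character $\chi$ of $M$ defines an equivariant line bundle of degree zero on $\widetilde X$. The product of the isotropy eigenvalues of such a bundle is $1$. Hence $\chi(\prod w_i(t_i))=1$ for all $\chi$, where $w_i$ records the position of the reduction at $x_i$. This contradicts genericity.
\end{proof}

Let $\cM$ be the stack of stable parabolic Higgs bundles of all types. Let $d_1,\dots,d_r$ be the degrees of the basic invariants of $W$, and put
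\[
\cA=H^0(X,\lie c_L)=\bigoplus_jH^0(X,L^{d_j}),\qquad \cB=\cA\times_{\lie c^n}\lie t^n,
\]
as in \cite{Yun}. Evaluation at $D$ is a surjective linear map $\cA\to\lie c^n$. So $\cB$ is an affine space on which $\C^*$ acts linearly with positive weights. By Riemann--Roch its dimension is
\[
d_\cB=d+nr,\qquad\text{where}\quad d=(g-1)\dim G+n\dim G/B.
\]
The invariant polynomials of $\varphi$ and the element $\res\varphi$ define the \emph{Hitchin map} $h\colon\cM\to\cB$. It is equivariant for the action $\lambda\cdot(E,\varphi)=(E,\lambda\varphi)$ of $\C^*$. We use the following standard fact.

\begin{proposition}\label{prop:proper}
The stack $\cM$ is a separated Deligne--Mumford stack of finite type, and $h$ is proper.
\end{proposition}

Indeed, semistable logarithmic Higgs bundles on $\widetilde X$ have a moduli space which is proper over its Hitchin base \cite{Fal,AHH,FZ}. The moduli space of equivariant objects is finite over it, by Luna's theorem on fixed loci \cite{Lun}. See also \cite[Theorem 13]{BKV} for the strongly parabolic case.

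\subsection{Deformation theory}

\begin{proposition}\label{prop:smooth}\mbox{}
\begin{enumerate}
\item The map $\res\colon\cM\to\lie t^n$ is smooth of relative dimension $2d$. Its relative tangent bundle has a non-degenerate alternating form $\Omega$ of weight $1$ for $\C^*$.
\item The stack $\cM$ has a nowhere vanishing volume form $\omega$ of weight $d_\cB$.
\item Every connected component of $\cM$ dominates $\cB$.
\end{enumerate}
\end{proposition}

\begin{proof}
Deformations with fixed $\res\varphi$ are controlled by the complex
\[
C^\bullet\colon\ \lie b(E)\xrightarrow{[\varphi,-]}\lie n(E)\otimes L.
\]
The Killing form gives $\lie n(E)\otimes L\cong\lie b(E)^*\otimes K$, so $C^\bullet$ is its own Serre dual. Stability gives $\HH^0(C^\bullet)=0$, hence $\HH^2(C^\bullet)=0$, and $\res$ is smooth. The relative tangent space $\HH^1(C^\bullet)$ has dimension $-2\chi(\lie b(E))=2d$, and Serre duality gives $\Omega$. This form has weight $1$ because $\C^*$ scales only the second term of $C^\bullet$. For (2), multiply $\Omega^d$ by a constant volume form on $\lie t^n$.

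The fibre $h^{-1}(0)$ is isotropic for $\Omega$ \cite[\S3.1]{BKV}, so it has dimension at most $d$. The points of $\cB$ whose fibre has larger dimension form a closed $\C^*$-invariant set which misses $0$, and so there are none. Since $\cM$ has pure dimension $d+d_\cB$, (3) follows.
\end{proof}

\subsection{Fixed loci}

Let $\zeta=\exp(2\pi\sqrt{-1}\,\theta)$, with $0\leq\theta<1$, be a root of unity of order $m$.

\begin{definition}
The \emph{fixed stack} $\cF$ parametrizes the triples $(E,\varphi,\gamma)$, where $(E,\varphi)\in\cM$ and $\gamma$ is an automorphism of the parabolic bundle $E$ such that $\Ad(\gamma)\varphi=\zeta\varphi$.
\end{definition}

Like an inertia stack, $\cF$ is smooth, and it is finite over $\cM$. Hence $h$ maps it properly to the fixed subspace $\cB^\zeta$.

Scaling by $\zeta$ and then transporting by $\gamma^{-1}$ defines an automorphism $T_\gamma$, of finite order, of the tangent space to $\cM$ at $(E,\varphi)$. Write its eigenvalues as $\exp(2\pi\sqrt{-1}\,a_j)$ with $0\leq a_j<1$.

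\begin{definition}\label{def:index}
The \emph{index} of $(E,\varphi,\gamma)$ is $\ind=2\bigl(\sum_ja_j-\theta d_\cB\bigr)$.
\end{definition}

The index is locally constant on $\cF$. It is an even integer, because $\det T_\gamma=\zeta^{d_\cB}$ by Proposition~\ref{prop:smooth}(2).

Regard the elements of $\Gamma=H^1(X,Z)$ as $Z$-torsors trivialized at $x_1$. Twisting by them is an action of $\Gamma$ on $\cM$ which commutes with $\C^*$. It preserves $h$, $\omega$, the type, and the $T$-torsor induced by the reduction at $x_1$. Thus $\Gamma$ acts on $\cF$ and preserves the index.

Let $\Pi\cong\pi_1G$ be the kernel of the universal cover $G^{\mathrm{sc}}\to G$. We have $H^2(X\smallsetminus x_1,\Pi)=0$ and $H^1(X\smallsetminus x_1,\Pi)=H^1(X,\Pi)$. Therefore the isomorphism classes of lifts of $E|_{X\smallsetminus x_1}$ to $G^{\mathrm{sc}}$ form a principal $H^1(X,\Pi)$-cover
\[
\Lambda\longrightarrow\cM.
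\]
An automorphism $\gamma$ of $E$ acts on the fibre of $\Lambda$ by an element of $H^1(X,\Pi)$, namely the class of the $\Pi$-torsor of local lifts of $\gamma$. This defines a locally constant function
\[
w\colon\cF\longrightarrow H^1(X,\Pi).
\]
The group $\check\Pi$ is Cartier dual to $Z$. So Poincar\'e duality identifies $H^1(X,\check\Pi)$ with the character group $\Gamma^\vee$ of $\Gamma$. We denote the pairing by $\langle\,,\rangle$.

\section{The generic fibre of the Hitchin map}\label{sec:generic}

\subsection{Dual abelian varieties}

Choose a positive definite $W$-invariant integral form on the cocharacter lattice of $T$. It defines a $W$-equivariant isogeny $T\to\check T$. We use its differential to identify $\lie t$, $\lie c$, $\cA$ and $\cB$ with their counterparts for $\check G$.

We recall some facts from \cite[\S\S2, 4]{Ngo} and \cite[\S2]{CZ}. The regular centralizer $J$ is a smooth commutative group scheme over $\lie c$. It is an open subgroup of the group scheme $J^1$ of $W$-invariants in the Weil restriction of $T$ along $\lie t\to\lie c$. For $a\in\cA$, the torsors on $X$ under $J_a=a^*J$ form a Picard stack $\cP_a$, and these form a smooth family $\cP\to\cA$. One has $\Lie J_a=\bigoplus_jL^{1-d_j}$, so the spaces $H^1(X,\Lie J_a)$ form a vector bundle $\Lie\cP$ on $\cA$. The Higgs bundles over $a$ whose Higgs field is everywhere regular form a $\cP_a$-torsor, whenever there are any.

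For such a Higgs bundle, a parabolic structure is the same as a lift of $a$ to $\cB$. This is because, over the regular locus, the Grothendieck--Springer map is the base change of $\lie t\to\lie c$.

Let $\cA^\diamond$ be the set of sections transverse to the discriminant. It is open, and it is non-empty because the $L^{d_j}$ are very ample. Let $\cB^\diamond$ be the set of points over $\cA^\diamond$ whose $n$ components in $\lie t$ are regular.

\begin{theorem}[{\cite{DP}, \cite[Theorem 1.2.1 and \S\S2--3]{CZ}}]\label{thm:DP}
The following hold over $\cA^\diamond$.
\begin{enumerate}
\item Every Higgs field is everywhere regular. The stack $\cP_a$ has $|\pi_1G|$ components, and its objects have automorphism group $Z$. The coarse spaces of the neutral components form an abelian scheme $A$.
\item The abelian schemes $A$ and $\check A$ are dual.
\item The inclusion $Z\subset J$ embeds $\Gamma$ in $A$. The dual of $A\to A/\Gamma$ is the isogeny $\check A^{\mathrm{sc}}\to\check A$ induced by the universal cover of $\check G$. Its kernel is $H^1(X,\check\Pi)$, and the two kernels are paired by Poincar\'e duality, up to sign.
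\end{enumerate}
\end{theorem}

A Higgs bundle over $\cA^\diamond$ has no reduction to a proper parabolic subgroup, since its cameral cover is irreducible. It is therefore stable for all weights.

\subsection{Rational points}

\begin{lemma}\label{lem:point}
Let $F$ be a field of characteristic zero over which $(X,D)$ is defined, and take $G$ split over $F$. Let $a\in\cA(F)$ and $x\in X(F)$. Suppose that $a(x)$ lifts to a regular $F$-point of $\lie t\otimes L_x$, and that $L|_{X\smallsetminus x}$ has a square root over $F$. Then, for each type, there is an everywhere regular Higgs bundle of that type over $a$, defined over $F$, whose restriction to $X\smallsetminus x$ lifts to $G^{\mathrm{sc}}$ over $F$.
\end{lemma}

\begin{proof}
The Kostant section attached to the square root gives a regular $G^{\mathrm{sc}}$-Higgs bundle on $X\smallsetminus x$ with invariants $a$. Consider the induced $G$-Higgs bundle. Let $z$ be a coordinate at $x$. By Hensel's lemma, $a$ lifts to a regular section of $\lie t\otimes L$ on the formal disc, which we view as a Higgs field on the trivial bundle.

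Over $F((z))$, the isomorphisms between these two Higgs bundles form a torsor under the split torus $T$. It is trivial by Hilbert's Theorem 90, so the two can be glued. Composing the gluing with $z^\lambda$, for a cocharacter $\lambda$ of $T$, changes the type by the class of $\lambda$. Hence every type occurs.
\end{proof}

Together with Theorem~\ref{thm:DP}(1), this shows that a fibre $\cM_b$ with $b\in\cB^\diamond$ has exactly one component of each type.

\subsection{Volume forms}

Let $db$ be a constant volume form on $\cB$.

\begin{proposition}\label{prop:forms}
There are an isogeny $j\colon A\to\check A$ and invariant relative volume forms $\eta$ and $\check\eta$ with $\eta=j^*\check\eta$, such that the following holds. After rescaling $\omega$ and $\check\omega$ by a constant on the substack of each type, we have
\[
\omega=\eta\wedge db\quad\text{and}\quad\check\omega=\check\eta\wedge db\qquad\text{over }\cB^\diamond.
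\]
\end{proposition}

\begin{proof}
The isogeny $T\to\check T$ induces a homomorphism $J^1\to\check J^1$, which maps neutral components to neutral components. Precompose it with multiplication by an integer killing the component groups of the fibres of $J$. We get a homomorphism $J\to\check J$ which is an isomorphism on Lie algebras. It induces the isogeny $j$, and an isomorphism $\Lie\cP\cong\Lie\check\cP$ over the whole of $\cA$. Let $\check\eta$ generate $\det(\Lie\check\cP)^*$ on the affine space $\cA$, and let $\eta$ be its pullback.

Let $U\subset\cA$ be the set of sections which are generically regular semisimple and do not lie in the closure of the image of the Hitchin base of a proper Levi subgroup. The complement of $U$ has codimension at least $2$. Indeed, evaluation of $\cA$ at two points of $X$ is surjective, which deals with the first condition. For the second, Riemann--Roch shows that the Hitchin base of a proper Levi subgroup has dimension at most $\dim\cA-\deg L$. As $\cB\to\cA$ is finite, the preimage $U'\subset\cB$ of $U$ also has complement of codimension at least $2$.

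Over $U'$ there are no compatible reductions to proper parabolic subgroups, so every parabolic Higgs bundle is stable. Let $\cM'\subset\cM$ be the open substack of everywhere regular Higgs bundles of one fixed type over $U'$. It is smooth over $U'$, with relative tangent bundle $h^*\Lie\cP$. It maps onto $U'$, by Lemma~\ref{lem:point} with $F=\C$.

The ratio $\omega/(\eta\wedge db)$ is thus an invertible function on $\cM'$. Over $\cB^\diamond$ the fibres of $\cM'$ are proper and connected, so this ratio comes from a rational function on $\cB$. That function has neither zeros nor poles on $U'$, and hence is constant. The same argument applies to $\check G$.
\end{proof}

From now on $\omega$ and $\check\omega$ are normalized in this way.

\section{\texorpdfstring{$p$}{p}-adic volumes}\label{sec:volumes}

\subsection{Spreading out}

Let $N_0$ be a common multiple of the orders of the automorphism groups in $\cM$ and $\check\cM$. In particular $|Z|$ and $|\check Z|$ divide $N_0$. Put $N=mN_0$ and $\xi=\exp(-2\pi\sqrt{-1}/N)$.

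Choose a subring $R\subset\C$, smooth and of finite type over $\Z$, which contains $\xi$ and in which $N$ and $\deg j$ are invertible. After enlarging $R$, we may assume that the objects and properties of Sections~\ref{sec:higgs} and~\ref{sec:generic} spread out to $R$, for both groups. Thus $\cM$ is smooth over $R$ and proper over $\cB$, its automorphism groups have order dividing $N_0$, and $\omega$ generates its canonical bundle. The groups $\Gamma$ and $\Gamma^\vee$ are constant. We also require that a square root of $L|_{X\smallsetminus x_1}$ be defined over $R$.

Fix a closed point of $\operatorname{Spec}R$, with residue field $k_0$ of characteristic $p$, and lift it to a homomorphism from $R$ to the Witt vectors of $k_0$. Let $k$ be a finite extension of $k_0$ with $q$ elements. Let $\cO$ be its ring of Witt vectors and $F$ the fraction field of $\cO$, with $|p|=q^{-1}$. We base change everything to $\cO$.

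For $u\in\Gamma$, let $\cM^u$ be the twist of $\cM$ by the unramified $\Gamma$-torsor over $\cO$ with Frobenius $u$. It inherits $h$, $\omega$ and the scaling action. Its fixed stack is the twist $\cF^u$ of $\cF$.

The groupoid $\cM^u(F)$ is locally the quotient of an $F$-analytic manifold by a finite group. The form $\omega$ defines a measure on it, in which a point is weighted by the inverse of the order of its automorphism group. A nowhere dense closed substack has measure zero.

\subsection{Balls of fractional radius}

Let $F'=F(\varpi)$ with $\varpi^N=p$, and let $\cO'$ be its ring of integers. The Galois group of $F'/F$ is generated by $\sigma\colon\varpi\mapsto\xi\varpi$. Put $e=N\theta$, a multiple of $N_0$, so that $\xi^{-e}=\zeta$. For $\beta\in\cB^\zeta(k)$ define the ball
\[
\cB(\beta)=\{b\in\cB(F)\mid\varpi^{-e}\cdot b\text{ lies in }\cB(\cO')\text{ and reduces to }\beta\}.
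\]
When $\zeta=-1$, this amounts to dividing the Higgs field by $\sqrt p$.

\begin{proposition}\label{prop:ball}
There is a reduction map from $\{x\in\cM^u(F)\mid h(x)\in\cB(\beta)\}$ to the set of isomorphism classes in $\cF^u_\beta(k)$. The preimage of a class $(y,\gamma)$ has volume
\[
\frac{q^{\ind(y,\gamma)/2-\dim\cM}}{|\Aut(y,\gamma)|}.
\]
Moreover, there is a generator of the tame inertia group of $F$ with the following property: if $u=1$ and $x$ reduces to $(y,\gamma)$, then it acts on the geometric fibre $\Lambda_x$ by $w(y,\gamma)$.
\end{proposition}

\begin{proof}
Call a point $x'$ of $\cM^u$ over $F'$ or $\cO'$ \emph{equivariant} if it is equipped with an isomorphism $\sigma x'\cong\zeta\cdot x'$ whose $N$th iterate is the identity. By Galois descent,
\[
x\longmapsto x'=\varpi^{-e}\cdot x
\]
is an equivalence between $\cM^u(F)$ and the groupoid of equivariant $F'$-points.

Suppose that $h(x)\in\cB(\beta)$, so that $h(x')$ is integral. The point $x'$ is already defined over $F(\varpi^{N_0})$. By the valuative criterion for proper tame morphisms \cite[Theorem 3.1]{BV}, it extends to a representable map from a root stack of the ring of integers of that field. The order of the root divides the order of an automorphism group, and hence divides $N_0$. Therefore $x'$ extends to $\cO'$. As $\cM^u$ is separated, the extension is unique, and isomorphisms extend too. So the groupoid in the statement is that of the equivariant $\cO'$-points whose image in $\cB$ reduces to $\beta$.

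Since $\sigma$ acts trivially on $k$, reduction modulo $\varpi$ gives a point $y\in\cM^u(k)$ with an isomorphism $\gamma\colon y\to\zeta\cdot y$. This is a point of $\cF^u_\beta(k)$. Every point of $\cF^u$ satisfies $\gamma^N=1$, because $\gamma^m$ is an automorphism of $y$.

Fix $(y,\gamma)$ and put $\delta=\dim\cM$. The deformations of $y$ are pro-represented by $\cO[[z_1,\dots,z_\delta]]$. Scaling by $\zeta$, followed by $\gamma^{-1}$, acts on this formal disc with order dividing $N$. Since $N$ is invertible and $\xi\in\cO$, we can choose the coordinates so that it multiplies $z_j$ by $\exp(2\pi\sqrt{-1}\,a_j)=\xi^{N(1-a_j)}$. Here the $a_j$ are those of Definition~\ref{def:index}.

The equivariant lifts of $(y,\gamma)$ are the points $(z_j)\in(\varpi\cO')^\delta$ with $\sigma z_j=\xi^{N(1-a_j)}z_j$. Since $0<N(1-a_j)\leq N$, they are given by
\[
z_j=\varpi^{N(1-a_j)}v_j,\qquad v\in\cO^\delta.
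\]
The preimage of the class of $(y,\gamma)$ is the quotient of this polydisc by $\Aut(y,\gamma)$, and the $v_j$ are $F$-analytic coordinates for $x$.

On the formal disc, $\omega$ is a unit times $dz_1\wedge\dots\wedge dz_\delta$. As $x=\varpi^e\cdot x'$ and $\omega$ has weight $d_\cB$, the measure on the polydisc is
\[
|\varpi|^{ed_\cB+N\sum_j(1-a_j)}\,|dv|=q^{\sum_j a_j-\theta d_\cB-\delta}\,|dv|=q^{\ind/2-\delta}\,|dv|.
\]
This gives the volume.

Finally, $\Lambda$ depends only on the underlying bundle, and it is finite \'etale. So $\Lambda_x=\Lambda_{x'}$ is identified with $\Lambda_y$. Under this identification, an element of inertia lifting $\sigma$ acts through $\gamma^{\pm1}$, with a sign that does not depend on $x$. The last assertion follows.
\end{proof}

For any $F$-point $x$ of $\check\cM$, we write $w(x)\in\Gamma^\vee$ for the element by which this generator of inertia acts on $\check\Lambda_x$.

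\subsection{Volumes of the fibres}

\begin{proposition}\label{prop:fibre}
For all $b\in\cB^\diamond(F)$ and $u\in\Gamma$,
\[
\int_{\cM^u_b(F)}|\eta|=\int_{\check\cM_b(F)}\langle u,w(x)\rangle\,|\check\eta|.
\]
\end{proposition}

\begin{proof}
We start with the left-hand side. The point $b$ includes a regular lift to $\lie t(F)$ at $x_1$. So Lemma~\ref{lem:point} applies, and each of the $|\pi_1G|$ components of $\cM_b$ has an $F$-point. Its coarse space is thereby identified with $A_b$, on which $\Gamma$ acts by translations. The coarse space of each component of $\cM^u_b$ is then the $A_b$-torsor $A_b^u$, whose class is the image of the unramified class $u$ under $H^1(F,\Gamma)\to H^1(F,A_b)$.

Over an $F$-point of $A^u_b$, the stack $\cM^u_b$ is a $Z$-gerbe. The $T$-torsor at $x_1$ maps this gerbe to the classifying stack of $T$, compatibly with the inclusion $Z\subset T$. Hence its class lies in the kernel of $H^2(F,Z)\to H^2(F,T)$. That kernel is zero, since $T/Z$ is a split torus and so $H^1(F,T/Z)=0$. The gerbe is therefore neutral. Its $F$-points have total weight $|H^1(F,Z)|/|Z|$, which equals $|Z|$ because $|Z|$ divides $q-1$. We conclude that the left-hand side is
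\begin{equation}\label{eq:left}
|\pi_1G|\,|Z|\int_{A_b(F)}|\eta|
\end{equation}
if $A^u_b$ is the trivial torsor, and is zero otherwise.

On the right-hand side, identify the coarse space of each component with $\check A_b$, using the point given by Lemma~\ref{lem:point}. That point comes with an $F$-rational lift to $\check G^{\mathrm{sc}}$ away from $x_1$. Twisting this lift by torsors under the regular centralizer of $\check G^{\mathrm{sc}}$ identifies $\check\Lambda$ with the pullback of $\check A^{\mathrm{sc}}_b\to\check A_b$. Consequently, on every component, $w$ is the connecting homomorphism
\[
\partial\colon\check A_b(F)\longrightarrow H^1(F,\Gamma^\vee)
\]
followed by evaluation on the generator of inertia. In particular $\chi=\langle u,w(-)\rangle$ is a character of the compact group $\check A_b(F)$. The gerbes are neutral as before. So the right-hand side is
\begin{equation}\label{eq:right}
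|\pi_1\check G|\,|\check Z|\int_{\check A_b(F)}|\check\eta|
\end{equation}
if $\chi$ is trivial, and is zero otherwise.

Tate duality identifies $H^1(F,A_b)$ with the character group of $\check A_b(F)$ \cite[I, \S3]{Mil}. By Theorem~\ref{thm:DP}(3), the class of $A^u_b$ corresponds, up to sign, to $x\mapsto u\cup\partial x$. Since $u$ is unramified, this cup product pairs $u$ with the value of $\partial x$ on a generator of tame inertia. It is thus a power of $\chi$ with exponent prime to $N$. Hence $A^u_b$ is trivial if and only if $\chi$ is trivial.

It remains to compare \eqref{eq:left} and \eqref{eq:right}. We have $|\pi_1G|=|\check Z|$ and $|Z|=|\pi_1\check G|$. By \cite[Proposition 2.2]{GWZ2}, if $j$ is an isogeny of degree prime to $p$ between dual abelian varieties over $F$, then their groups of $F$-points have the same volume for $j^*\check\eta$ and $\check\eta$. This finishes the proof.
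\end{proof}

The proof shows that both sides are unchanged if $u$ is replaced by $u^{-1}$. The sign conventions for Frobenius and for the pairing therefore play no role.

\section{Duality for the fixed loci}\label{sec:duality}

Consider the following complex on $\cB^\zeta$:
\[
\cK=\bigoplus_{Y\in\pi_0(\cF)}Rh_*\C_Y[-\ind Y].
\]
For $\kappa\in\Gamma^\vee$, let $\cK_\kappa$ be the summand on which $\Gamma$ acts by $\kappa$. Let $\check\cK^\kappa$ be the summand of $\check\cK$ given by the components $Y$ of $\check\cF$ with $w(Y)=\kappa$.

\begin{theorem}\label{thm:higgs}
For every root of unity $\zeta$, all generic weights for $G$ and $\check G$, and every $\kappa\in\Gamma^\vee$, we have $\cK_\kappa\cong\check\cK^\kappa$. In particular $\cK\cong\check\cK$.
\end{theorem}

\begin{proof}
Fix $k$, $u$ and $\beta$ as in Section~\ref{sec:volumes}. By Proposition~\ref{prop:smooth}(3), the points lying outside $\cB^\diamond$ have measure zero in $\cM^u(F)$ and in $\check\cM(F)$. Integrate Proposition~\ref{prop:fibre} over $\cB(\beta)\cap\cB^\diamond(F)$ against $|db|$. By Proposition~\ref{prop:forms} and Fubini's theorem, we obtain
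\[
\int_{h^{-1}\cB(\beta)}|\omega|=\int_{\check h^{-1}\cB(\beta)}\langle u,w(x)\rangle\,|\check\omega|,
\]
where the first integral is taken in $\cM^u(F)$. Proposition~\ref{prop:ball} turns this into
\begin{equation}\label{eq:count}
\sum_{f\in\cF^u_\beta(k)}\frac{q^{\ind(f)/2}}{|\Aut f|}
=\sum_{f\in\check\cF_\beta(k)}\langle u,w(f)\rangle\,\frac{q^{\ind(f)/2}}{|\Aut f|}.
\end{equation}

Choose a prime $l\neq p$ and an isomorphism $\overline\Q_l\cong\C$. Form the $l$-adic versions of $\cK$ and $\check\cK$ over $k_0$, giving the part of index $2i$ the Tate twist $(-i)$. They are pure of weight zero, because $\cF$ and $\check\cF$ are smooth tame Deligne--Mumford stacks which are proper over $\cB^\zeta$. By the trace formula \cite{Beh}, equation \eqref{eq:count} says that
\[
\sum_\kappa\langle u,\kappa\rangle\Tr(\Fr_k,(\cK_\kappa)_\beta)
=\sum_\kappa\langle u,\kappa\rangle\Tr(\Fr_k,(\check\cK^\kappa)_\beta)
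\]
for every $u\in\Gamma$. By independence of characters, $\cK_\kappa$ and $\check\cK^\kappa$ have the same trace function over every finite extension $k$ of $k_0$.

They therefore have the same class in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{Lau}. The $i$th perverse cohomology sheaf of either complex is pure of weight $i$, so the classes agree for each $i$ separately. Over $\overline k_0$, a pure complex is the sum of its shifted perverse cohomology sheaves, and these are semisimple \cite[5.3.8, 5.4.5]{BBD}. So the two complexes are isomorphic over $\overline k_0$. This holds at every closed point of $\operatorname{Spec}R[1/l]$. By \cite[\S6.1]{BBD}, they are isomorphic over $\C$.
\end{proof}

\section{Surface group representations in real groups}\label{sec:real}

\subsection{Real character varieties}

Let $H\subset G$ be a maximal compact subgroup and $\tau$ the corresponding conjugation. For $s\in H$, let $G_s$ be the fixed group of $\Ad(s)\circ\tau$. The square of this automorphism is $\Ad(s^2)$. So $G_s$ is a real form of the centralizer of $s^2$, and its maximal compact subgroup is the centralizer of $s$ in $H$. Let $c_i$ be a small loop around $x_i$.

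\begin{definition}
We denote by $\cR_s$ the space of homomorphisms $\rho\colon\pi_1(X\smallsetminus D)\to G_s$ such that each $\rho(c_i)$ is conjugate in $G$ to $t_i$, modulo conjugation by $G_s$.
\end{definition}

By Definition~\ref{def:generic}(2), a representation in $G$ with this boundary holonomy does not lie in a proper parabolic subgroup. It is therefore reductive, with finite centralizer.

From now on $\zeta=-1$. The next statement is the parabolic form of the description of fixed points in \cite{Hit,GR}.

\begin{proposition}\label{prop:nah}
The coarse space of $\cF$ is homeomorphic to $\coprod_{[s]}\cR_s$, where $[s]$ runs over the conjugacy classes of $H$. In particular, only finitely many of the $\cR_s$ are non-empty.
\end{proposition}

\begin{proof}
At a point of $\cF$ we have $\res\varphi=-\res\varphi$, so $(E,\varphi)$ is strongly parabolic. We apply the non-abelian Hodge correspondence \cite{Hit,Cor,Sim} equivariantly on $\widetilde X$; see also \cite{BGM}. There is a unique invariant reduction to $H$ solving Hitchin's equations. If $\nabla$ is its Chern connection, then $\nabla+\varphi-\tau\varphi$ is flat. With the loops suitably oriented, its monodromy $\rho$ sends $c_i$ to a conjugate of $t_i$. Conversely, every such $\rho$ has a unique equivariant harmonic map to $G/H$. These constructions are continuous, mutually inverse and compatible with isomorphisms.

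Changing the sign of $\varphi$ keeps the reduction and replaces $\rho$ by $\tau\rho$. By uniqueness, $\gamma$ preserves the reduction. So, in a unitary frame at the base point, $\gamma^{-1}$ is an element $s\in H$ with $s\,\tau(\rho)\,s^{-1}=\rho$, and $s$ determines $\gamma$. Thus $\rho$ takes values in $G_s$. The conjugacy class of $s$ is locally constant on $\cF$, because $s^N=1$.

Conversely, suppose that $\rho$ takes values in $G_s$. By uniqueness, its harmonic map lands in the fixed set of the isometry $xH\mapsto s\tau(x)H$. This set is the $G_s$-orbit of the origin. After conjugating by $G_s$, we may assume that the frame at the base point is unitary, and then $s$ defines $\gamma$. In both constructions the remaining freedom is conjugation by $G_s\cap H$, so they are mutually inverse.
\end{proof}

Under this homeomorphism, $\Gamma=\mathrm{Hom}(\pi_1X,Z)$ acts by multiplication of representations. Up to inversion, the class $w$ is the composite of $\rho$ with the homomorphism
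\[
G_s\longrightarrow\Pi,\qquad x\longmapsto\tilde s\,\tau(\tilde x)\,\tilde s^{-1}\tilde x^{-1},
\]
where tildes denote lifts to $G^{\mathrm{sc}}$. For $G_s=\SO(a,b)$ with $a+b$ odd, this homomorphism detects the non-identity component. So $w$ is the first Stiefel--Whitney class.

\subsection{The index}

Let $\rho\in\cR_s$. The tangent space at $\rho$ to the $G$-character variety with fixed boundary classes is $\HH^1(C^\bullet)$, and $T_\gamma$ acts on it as the derivative of $\Ad(s)\circ\tau$. Let $\omega_\R$ be the real part of the Goldman form, scaled so as to be the K\"ahler form of the Higgs bundle complex structure \cite{Hit}.

\begin{proposition}\label{prop:index}
The index at $\rho$ is half the number of negative squares of the real quadratic form $v\mapsto\omega_\R(v,T_\gamma v)$. In particular it is non-negative. It is zero if $s^2\in Z$.
\end{proposition}

\begin{proof}
On the quotient $\lie t^n$ of the tangent space to $\cM$, the map $T_\gamma$ is $-1$. This contributes $nr/2$ to $\sum a_j$. On $\HH^1(C^\bullet)$ it multiplies $\Omega$ by $-1$. So the exponents there come in $d$ pairs $(a,a')$ with $a+a'\equiv\frac12$ modulo $\Z$. The sum $a+a'$ is $\frac32$ if $a>\frac12$, in which case also $a'>\frac12$, and it is $\frac12$ otherwise.

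Since $d_\cB=d+nr$, the index equals the number of exponents greater than $\frac12$. On a complex eigenline with exponent $a$, the quadratic form is $\sin(2\pi a)\,|v|^2$. This proves the first assertion. If $s^2\in Z$, then $T_\gamma^2=1$, and all exponents are $0$ or $\frac12$.
\end{proof}

\begin{remark}
Let $V\subset\lie b(E)$ be the sum of the eigensheaves of $\Ad(\gamma^{-1})$ whose eigenvalues have negative imaginary part. Decomposing $C^\bullet$ and using Serre duality gives
\[
\ind=-2\chi(V)=2\bigl((g-1)\rk V-\deg V\bigr).
\]
Thus $\ind\geq0$ is an inequality of Milnor--Wood type. The twisted sectors which contribute in degree zero are those on which the Toledo-type invariant $\deg V$ attains this bound.
\end{remark}

\subsection{The duality theorem}

Recall the graded space $\bH^*(G)$ of \eqref{eq:total} and its two decompositions.

\begin{theorem}\label{thm:real}
Let $G$ be a connected complex semisimple group, and choose any generic boundary classes for $G$ and for $\check G$. Then, for every $k$ and every $\kappa\in\Gamma^\vee$,
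\[
\bH^k(G)_\kappa\cong\bH^k(\check G)^\kappa.
\]
Hence $\bH^k(G)\cong\bH^k(\check G)$. None of these dimensions depends on the boundary classes.
\end{theorem}

\begin{proof}
Take hypercohomology in Theorem~\ref{thm:higgs} with $\zeta=-1$. A Deligne--Mumford stack has the same complex cohomology as its coarse space, so Proposition~\ref{prop:nah} gives the isomorphism. The classes for $G$ and for $\check G$ were chosen independently, so neither side depends on them.
\end{proof}

As the indices are non-negative, the case $k=0$ reads as follows.

\begin{corollary}
The groups $G$ and $\check G$ have the same number of components of index zero. More precisely, consider the permutation representation of $\Gamma$ on the components of index zero for $G$. The multiplicity of $\kappa$ in it is the number of components of index zero for $\check G$ with $w=\kappa$.
\end{corollary}

We now make the theorem explicit in types B and C. Write
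\[
P(G_s)=\sum_{Y\in\pi_0(\cR_s)}t^{\ind Y}P_t(Y),
\]
where $P_t$ is the Poincar\'e polynomial. For a real form of $G$, this is simply $P_t(\cR_s)$.

\begin{corollary}\label{cor:BC}
For every $\ell\geq1$,
\[
\sum_{a+b+c=\ell}P\bigl(\Sp(a,b)\times\Sp(2c,\R)\bigr)
=\sum_{\substack{a+b+2c=2\ell+1\\ b\text{ even}}}P\bigl(\SO(a,b)\times\SO^*(2c)\bigr),
\]
where the sums run over ordered triples of non-negative integers.
\end{corollary}

\begin{proof}
Take $G=\Sp(2\ell,\C)$ and $\check G=\SO(2\ell+1,\C)$. If $s^2$ has an eigenvalue other than $\pm1$ in the standard representation, then $G_s$ preserves the corresponding isotropic eigenspace, and $\cR_s$ is empty. So only elements $s$ with eigenvalues $\pm1$ and $\pm\sqrt{-1}$ contribute. Their conjugacy classes are determined by the multiplicities.

In the symplectic case, let $1$, $-1$ and $\sqrt{-1}$ have multiplicities $2a$, $2b$ and $c$. The real group is then $\Sp(a,b)\times\Sp(2c,\R)$. In the orthogonal case, let the multiplicities be $a$, $b$ and $c$. Then $b$ is even, and the real group is $\SO(a,b)\times\SO^*(2c)$. Now apply Theorem~\ref{thm:real}.
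\end{proof}

For $\ell=2$, this is an identity in all degrees which has $\Sp(4,\R)$ on one side and $\SO(2,3)$ on the other.

\begin{remark}
For $G=\SL(2,\C)$, $n=1$ and $\kappa\neq1$, the theorem can be checked by hand. The $\SU(2)$-character variety has no cohomology of type $\kappa$. The $\SL(2,\R)$-character variety retracts onto the $2^{2g}$-fold covers of $\Sym^kX$ for $0\leq k\leq2g-2$, each occurring twice. These covers are the moduli spaces of rank one quadratic pairs of \cite[\S2.2]{GO}. The $\kappa$-part of the cohomology of the $k$th cover lies in degree $k$ and has dimension $\binom{2g-2}{k}$.

On the dual side, the $\SO(1,2)$-representations with $w_1=\kappa$ form two components. Each is a vector bundle over a Prym variety of dimension $g-1$. Both sides thus have Poincar\'e polynomial $2(1+t)^{2g-2}$. In particular, the duality does not match components one by one: the cohomology of a single Prym variety is spread over many Toledo invariants.
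\end{remark}

\begin{remark}
Two cases are not covered. Without punctures there are strictly semistable Higgs bundles, and Proposition~\ref{prop:ball} does not apply. So the coincidence for closed surfaces noted in the introduction motivates Theorem~\ref{thm:real} but is not deduced from it. Real forms without a compact Cartan subgroup, such as $\SL(3,\R)$, are excluded for a similar reason: their elliptic classes are never generic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).

\bibitem{ABC} M. Aparicio-Arroyo, S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. B. Gothen, A. Oliveira, \emph{$\SO(p,q)$-Higgs bundles and higher Teichm\"uller components}, Invent. Math. \textbf{218} (2019).

\bibitem{BS} V. Balaji, C. S. Seshadri, \emph{Moduli of parahoric $\mathcal G$-torsors on a compact Riemann surface}, J. Algebraic Geom. \textbf{24} (2015).

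\bibitem{BKV} D. Baraglia, M. Kamgarpour, R. Varma, \emph{Complete integrability of the parahoric Hitchin system}, Int. Math. Res. Not. (2019); arXiv:1608.05454.

\bibitem{BaS} D. Baraglia, L. P. Schaposnik, \emph{Real structures on moduli spaces of Higgs bundles}, Adv. Theor. Math. Phys. \textbf{20} (2016).

\bibitem{Beh} K. Behrend, \emph{The Lefschetz trace formula for algebraic stacks}, Invent. Math. \textbf{112} (1993).

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BGM} O. Biquard, O. Garc\'ia-Prada, I. Mundet i Riera, \emph{Parabolic Higgs bundles and representations of the fundamental group of a punctured surface into a real group}, Adv. Math. \textbf{372} (2020).

\bibitem{BGG} S. B. Bradlow, O. Garc\'ia-Prada, P. B. Gothen, \emph{Maximal surface group representations in isometry groups of classical Hermitian symmetric spaces}, Geom. Dedicata \textbf{122} (2006).

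\bibitem{BV} G. Bresciani, A. Vistoli, \emph{An arithmetic valuative criterion for proper maps of tame algebraic stacks}, Manuscripta Math. \textbf{173} (2024); arXiv:2210.03406.

\bibitem{CZ} T.-H. Chen, X. Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. \textbf{153} (2017); arXiv:1403.3981.

\bibitem{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).

\bibitem{DL} J. Denef, F. Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compos. Math. \textbf{131} (2002).

\bibitem{DP} R. Donagi, T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012).

\bibitem{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993).

\bibitem{FZ} A. Fernandez Herrero, S. Zhang, \emph{Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic}, arXiv:2307.16755.

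\bibitem{GM} O. Garc\'ia-Prada, I. Mundet i Riera, \emph{Representations of the fundamental group of a closed oriented surface in $\Sp(4,\R)$}, Topology \textbf{43} (2004).

\bibitem{GR} O. Garc\'ia-Prada, S. Ramanan, \emph{Involutions and higher order automorphisms of Higgs bundle moduli spaces}, Proc. London Math. Soc. \textbf{119} (2019).

\bibitem{Gol} W. M. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. \textbf{93} (1988).

\bibitem{Got} P. B. Gothen, \emph{Components of spaces of representations and stable triples}, Topology \textbf{40} (2001).

\bibitem{GO} P. B. Gothen, A. G. Oliveira, \emph{Rank two quadratic pairs and surface group representations}, Geom. Dedicata \textbf{161} (2012).

\bibitem{GO2} P. B. Gothen, A. G. Oliveira, \emph{Topological mirror symmetry for parabolic Higgs bundles}, J. Geom. Phys. \textbf{137} (2019).

\bibitem{GWZ1} M. Groechenig, D. Wyss, P. Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020).

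\bibitem{GWZ2} M. Groechenig, D. Wyss, P. Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. \textbf{33} (2020); arXiv:1810.06739.

\bibitem{HT} T. Hausel, M. Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. \textbf{153} (2003).

\bibitem{Hit} N. J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem{Hit2} N. J. Hitchin, \emph{Higgs bundles and characteristic classes}, Arbeitstagung Bonn 2013, Progr. Math. \textbf{319}, Birkh\"auser, 2016.

\bibitem{Lau} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).

\bibitem{Lun} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. \textbf{29} (1975).

\bibitem{MS} D. Maulik, J. Shen, \emph{Endoscopic decompositions and the Hausel--Thaddeus conjecture}, Forum Math. Pi \textbf{9} (2021).

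\bibitem{Mil} J. S. Milne, \emph{Arithmetic Duality Theorems}, second edition, 2006.

\bibitem{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem{RY} M. Reeder, J.-K. Yu, \emph{Epipelagic representations and invariant theory}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{Sh} S. Shen, \emph{Mirror symmetry for parabolic Higgs bundles via $p$-adic integration}, Adv. Math. \textbf{443} (2024).

\bibitem{Sim} C. T. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{Yas} T. Yasuda, \emph{Motivic integration over Deligne--Mumford stacks}, Adv. Math. \textbf{207} (2006).

\bibitem{Yun} Z. Yun, \emph{Global Springer theory}, Adv. Math. \textbf{228} (2011).

\end{thebibliography}

\end{document}
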